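\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title[Congestion in hard-sphere fluids]{Finite time congestion in three dimensional viscous hard-sphere fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 35B44, 35C06}
\keywords{compressible Navier--Stokes equations, hard-sphere pressure, blow-up}

\begin{abstract}
We consider the three dimensional barotropic Navier--Stokes equations with constant viscosities and a pressure that behaves like $(1-\rho)^{-k}$ near the maximal density. For every $k>1$, $k\neq5$, we construct a smooth self-similar profile. We then obtain smooth solutions without vacuum that reach the maximal density in finite time, with unbounded pressure and velocity. The result applies to the Carnahan--Starling law.
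\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singularities of the compressible Navier--Stokes system
\begin{equation}
\rho_t+\dv(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla P(\rho)=\mu\Delta u+(\mu+\mu')\nabla\dv u, \tag{1.1}
\end{equation}
when $P(\rho)$ behaves like $(1-\rho)^{-k}$ as $\rho\to1$. Such hard-sphere laws account for the volume of the molecules. The standard example is the Carnahan--Starling law \cite{CS}, for which $k=3$. They also serve as models of congested flows (see \cite{BPZ,PZ}). For sufficiently large $k$, global weak solutions were constructed in \cite{FZ}, and later in \cite{NNR} for exterior domains. Weak--strong uniqueness was proved in \cite{FLN,Ch}. Weak solutions satisfy $\rho<1$ almost everywhere. These works leave open whether the singular pressure keeps a smooth three dimensional flow away from $\rho=1$, and whether such a flow remains smooth.

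More is known for $P=\rho^\gamma$. A strong solution continues as long as $\nabla u\in L^1(0,T;L^\infty)$ (see \cite{HLX}) or, under a condition on the viscosities, as long as $\rho$ is bounded (see \cite{SWZ}). Smooth solutions that blow up were constructed in \cite{MRRS} from self-similar Euler flows. Further exponents were reached in \cite{BCG} and \cite{SWWZ}. In all of these examples the density becomes infinite, which a hard-sphere law forbids.

Our goal is to show that hard-sphere fluids develop singularities nevertheless. Near the maximal density, the free volume $g=1/\rho-1$ approximately solves the strongly damped wave equation
\begin{equation}
g_{tt}-\Delta g_t=\dv(g^{-k-1}\nabla g). \tag{1.2}
\end{equation}
We find two mechanisms that drive $g$ to zero. For $1<k<5$ the damping is asymptotically negligible, and we need an inviscid profile that is smooth across a sonic point. As in \cite{MRRS,BCG}, we look for it between two consecutive resonances. The argument of \cite{MRRS} requires a non-degeneracy condition, checked numerically. We avoid such a condition by counting the zeros of a bounded holomorphic function, using the complex time of the theory of unfolded saddle-nodes \cite{RT}. For $k>5$ we construct by shooting an exactly self-similar solution of (1.2), in which the viscosity acts at leading order. Neither construction covers $k=5$.

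The passage from a profile to a solution of (1.1) follows the scheme of \cite{MRRS,BCG}: weighted energy estimates, linear decay up to finitely many modes, and a topological argument. For $k>5$ we also split (1.2) into a heat equation and an ordinary differential equation, as is done for strongly damped waves in \cite{Pe,Kh}.

Section 2 contains the hypotheses and the theorems. The profiles are constructed in Sections 3 and 4, and the singular solutions in Section 5. Auxiliary lemmas are collected in the appendix.

\section{The problem and the main results}

We study (1.1) in $\mathbb R^3$ with
\begin{equation}
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad (\rho,u)\to(\rho_\infty,0)\ \text{ as }|x|\to\infty, \tag{2.1}
\end{equation}
under the following conditions:
\begin{align}
&\bullet\ \mu>0,\quad 2\mu+3\mu'\ge0,\quad 0<\rho_\infty<1, \tag{2.2}\\
&\bullet\ P'(\rho)=h(\rho)(1-\rho)^{-k-1},\quad h\in C^\infty((0,1]),\quad h>0,\quad k>1,\quad k\ne5. \tag{2.3}
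\end{align}
Examples are $P=\rho^\gamma(1-\rho)^{-k}$ with $\gamma\ge0$, and the Carnahan--Starling law $P=\rho(1+\rho+\rho^2-\rho^3)(1-\rho)^{-3}$.

A vector field is called radial if it has the form $v(|x|)x/|x|$. Such fields satisfy $\Delta u=\nabla\dv u$. By rescaling $x$ and $t$, we may assume that $2\mu+\mu'=1$ and $h(1)=1$.

\begin{definition}
The data $(\rho_0,u_0)$ are admissible if they are smooth and radial, $0<\rho_0<1$, and $(\rho_0-\rho_\infty,u_0)$ has compact support.
\end{definition}

Admissible data generate a unique maximal smooth solution (Lemma A.5). For $0<\beta<1$ we write
\[
K=k+1,\quad a=\frac{2(1-\beta)}K,\quad \alpha=\frac a\beta,\quad b=\frac{(k-1)\alpha}2,\quad P_0(g)=\frac{g^{-k}}k,
\]
so that $\beta b=1-a-\beta$. We also put $\jy=(1+|y|^2)^{1/2}$, and set $\iota=0$ if $k<5$ and $\iota=1$ if $k>5$. The first theorem provides the profiles.

\begin{theorem}
Let $k>1$, $k\ne5$. There exist $\beta$, a smooth radial function $G>0$ and a smooth radial field $\bar U$ on $\mathbb R^3$ such that
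\begin{equation}
\beta y\cdot\nabla G-aG=\dv\bar U,\qquad \beta y\cdot\nabla\bar U+\beta b\bar U+\nabla P_0(G)=\iota\Delta\bar U, \tag{2.4}
\end{equation}
\begin{equation}
G\asymp\jy^\alpha,\quad |\nabla^jG|\le C_j\jy^{\alpha-j},\quad |\nabla^j\bar U|\le C_j\jy^{-b-j},\quad\forall j\ge0. \tag{2.5}
\end{equation}
If $k>5$, then $\beta=1/2$. If $k<5$, then $\sqrt{(k-1)/(3k+1)}<\beta<1/2$, and the function $p=2+Ky\cdot\nabla G/G$ is positive and tends to $2/\beta$ at infinity.
\end{theorem}

The second theorem is our main result.

\begin{theorem}
Assume (2.2)--(2.3), and let $\beta$ be as in Theorem 2.1. There exist admissible data for which the smooth solution of (1.1), (2.1) has a finite life span $T$. With $d=\min\{1,\,T-t+|x|^{1/\beta}\}$, this solution satisfies, for $0\le t<T$,
\begin{gather}
C^{-1}d^{\,a}\le\frac1{\rho}-1\le Cd^{\,a},\qquad |u|\le Cd^{-\beta b}, \tag{2.6}\\
\|u(t)\|_{L^\infty}\ge C^{-1}(T-t)^{-\beta b},\qquad \|\nabla u(t)\|_{L^\infty}\le C(T-t)^{a-1}. \tag{2.7}
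\end{gather}
\end{theorem}

Thus $\rho(0,t)\to1$, and the pressure and the velocity blow up. At the same time $\rho$ is bounded above and away from zero, and $\nabla u\in L^1(0,T;L^\infty)$. Hence the continuation criteria of \cite{HLX,SWZ} do not extend to hard-sphere laws. The data are selected by a finite dimensional topological argument, and we make no claim of stability.

Sections 3, 4 and 5 each use their own auxiliary notation. Throughout, $r=|y|$.

\section{Inviscid profiles}

Let $1<k<5$. Put $\lambda=1/\beta$ and $\lambda_*=\sqrt{(3k+1)/(k-1)}$, so that $\lambda_*>2$. We let $\lambda$ vary in $(1,\lambda_*)$. Eliminating $\bar U$ from (2.4), we get
\begin{equation}
(\beta r\partial_r+1-a)(\beta r\partial_r-a)G=\dv(G^{-K}\nabla G). \tag{3.1}
\end{equation}
In the variables $Y=\beta^2r^2G^K$ and $p=rY_r/Y$, this becomes
\begin{equation}
KY(1-Y)p\,\frac{dp}{dY}=\cN(Y,p):=(p-2)(kp-3k-1)+YH(p), \tag{3.2}
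\end{equation}
where $H(p)=(p-2\lambda)(p+(k-1)\lambda)$.

We have $H<0$ on $[0,2]$, and $\cN(Y,0)=2(3k+1)(1-Y/Y_*)$ with $Y_*=\lambda_*^2/\lambda^2>1$. Hence, for $Y>0$, the quadratic $\cN(Y,\cdot)$ has roots $p_-(Y)<2<p_+(Y)$. On $[0,Y_*]$, the root $p_-$ decreases from $2$ to $0$, with $p_-'<0$. The sonic point is $(1,p_0)$, where $p_0=p_-(1)$. Its exponent is
\[
\kappa(\lambda)=-\frac{\cN_p(1,p_0)}{Kp_0}=\frac{p_+(1)}{p_0}-1>0.
\]
As $\lambda\to1$, we have $\cN(1,p)\to K(p-2)^2$, so $\kappa\to0$. At $\lambda_*$, the function $\kappa$ has a simple pole, so it increases to infinity near $\lambda_*$.

\begin{lemma}
(i) Equation (3.2) has an analytic solution $p_c$ on $[0,1)$ that decreases from $2$ to $p_0$.

(ii) Exactly one positive solution $q$ on $(1,Y_*)$ tends to $0$ at $Y_*$. It is decreasing, and $q(1+)=p_0$. Both $p_c$ and $q$ are analytic in $\lambda$.

(iii) A solution that exceeds $q$ near $Y=1$ extends to $(1,\infty)$, stays positive, and satisfies $p=2\lambda+O(Y^{-1/K})$ at infinity.
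\end{lemma}

\begin{proof}
(i) Lemma A.1 applies at $(0,2)$, where the exponent is $-1/2$. We find $p_c'(0)=H(2)/(3K)$ and $p_-'(0)=H(2)/K$. So $p_-<p_c<2$ near $0$, and in this region solutions decrease. At a first contact with $p_-$ we would have $p_c'=0>p_-'$, which is impossible. The limit at $Y=1$ is a root of $\cN(1,\cdot)$, since $(1-Y)^{-1}$ is not integrable.

(ii) The point $(Y_*,0)$ is a hyperbolic saddle of the field $(KY(1-Y)p,\cN)$. The slopes of its separatrices have product $H(0)/(KY_*(Y_*-1))<0$. Let $q$ be the left branch of the separatrix with negative slope. It starts in $0<p<p_-$, and we follow it to the left as in (i). Uniqueness and analyticity follow from the stable manifold theorem.

(iii) The solution is bounded above, since $p'<0$ for large $p$. By (ii), it cannot stay below $p_-$ up to $Y_*$. So $p(Y_1)\ge p_-(Y_1)=:\underline p>0$ for some $Y_1$. As $\cN(Y,\underline p)<0$ for $Y>Y_1$, we keep $p\ge\underline p$. Finally,
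\[
Yp'=-(p-2\lambda)\frac{p+(k-1)\lambda}{Kp}+O(Y^{-1}),
\]
and the fraction is at least $1/K$.
\end{proof}

Let $\cZ$ be the set of $\lambda\in(1,\lambda_*)$ for which $q$ extends analytically across $Y=1$.

\begin{lemma}
The set $\cZ$ has no accumulation point in $(1,\lambda_*)$.
\end{lemma}

\begin{proof}
Near any $\lambda_0$, Lemma A.2 transforms (3.2) at the sonic point into
\begin{equation}
xV'=\kappa V+c(\lambda)x^n,\qquad x=Y-1, \tag{3.3}
\end{equation}
where $V$ is increasing in $p$. If $\kappa(\lambda_0)$ is not an integer, then $c\equiv0$ and $q$ corresponds to $V=Ax^\kappa$. In this case $\cZ$ is locally given by $A=0$. If $\kappa(\lambda_0)=n$, then $q$ corresponds to
\[
V=Ax^\kappa+c\,\frac{x^n-x^\kappa}{n-\kappa},
\]
where the quotient means $x^n\log x$ for $\kappa=n$. Then $\cZ$ is locally given by $(n-\kappa)A=c$. Evaluation at a fixed small $x>0$ shows that $A$ is analytic in $\lambda$. So either the lemma holds, or $\cZ=(1,\lambda_*)$.

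Choose $\lambda$ with $\kappa=1$. If $q$ were analytic at $Y=1$, differentiation of (3.2) would give $Kp_0(\kappa-1)q'(1)=H(p_0)$. This is false, because $H(p_0)\ne0$.
\end{proof}

Next we show that $\cZ$ is sparse near $\lambda_*$.

\begin{lemma}
The sum of $1/\kappa(\lambda)$ over $\lambda\in\cZ\cap(2,\lambda_*)$ is finite.
\end{lemma}

\begin{proof}
\textit{Step 1.} Take $\eps=Y_*-1$ as a complex parameter, so that $\lambda=\lambda_*(1+\eps)^{-1/2}$. In this proof let $x=1-Y$ and $p=(x+\eps)\omega$. Since $\cN(Y,0)$ is a multiple of $x+\eps$, equation (3.2) becomes
\begin{equation}
-x(x+\eps)\omega_x=\Phi(x,\omega,\eps):=x\omega+\frac{\cN(1-x,(x+\eps)\omega)}{K(1-x)(x+\eps)\omega}, \tag{3.4}
\end{equation}
where $\Phi$ is holomorphic for small $x,\eps$ and $\omega\ne0$. Since $\cN_p(1,0)<0$ at $\lambda_*$, we have $\Phi(0,\omega,0)=\gamma\omega_0(\omega_0-\omega)/\omega$ for some $\gamma,\omega_0>0$. Fix a small disc $\mathbb D=\{|\omega-\omega_0|\le\sigma\}$. For small $x,\eps$ and $\omega\in\mathbb D$,
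\begin{equation}
|\Phi+\gamma(\omega-\omega_0)|\le\gamma\sigma/2,\qquad \re\Phi_\omega<0. \tag{3.5}
\end{equation}

Let $\re\eps>0$ and $|\eps|<\eps_0$, with $\eps_0$ small. The function $\Phi(-\eps,\cdot,\eps)$ has one zero inside $\mathbb D$. There the exponent $\Phi_\omega/\eps$ is not a positive number. By Lemma A.1, (3.4) has a solution through this point that is holomorphic near $x=-\eps$ and holomorphic in $\eps$.

Substitute $x=\eps/(e^{\eps t}-1)$. The equation becomes $\omega_t=\Phi$, and our solution is defined, with values in $\mathbb D$, when $\re(\eps t)$ is sufficiently negative. If the distance from $t$ to the poles $(2\pi i/\eps)\mathbb Z$ is at least $L$, then $|x|\le C(|\eps|+1/L)$. Fix $L$ large and then $\eps_0$ small. Call a path allowed if it keeps this distance and $|\arg\dot t|\le\pi/4$. By (3.5), the disc $\mathbb D$ is invariant along allowed paths. So the solution can be continued along them.

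Let $\vartheta=\arg\eps$. Define two paths that come from infinity to $-2L$ in the direction $e^{-i\vartheta/2}$, and then follow the segments from $-2L$ to $\pm2Li$ and from $\pm2Li$ to $2L$. The initial ray comes from $\re(\eps t)=-\infty$ and makes an angle of at least $\pi/4$ with the line of poles. So both paths are allowed. Denote the continuations by $\omega^\pm$, and put
\[
S(\eps)=\omega^+(2L)-\omega^-(2L).
\]
Small deformations of a path do not change the continuation. Hence $S$ is holomorphic in the half-disc, and $|S|\le2\sigma$.

\textit{Step 2.} We claim that, for real $\eps$, we have $S(\eps)=0$ if and only if $\lambda\in\cZ$. Consider the simply connected region
\[
0\le\im t\le\pi/\eps,\qquad |\re t|+|\im t|\ge2L.
\]
It is swept out by horizontal paths from the left, followed where necessary by segments of direction $e^{-i\pi/4}$ starting on $\im t=2L$. So $\omega^+$ is holomorphic there, with values in $\mathbb D$. The upper edge corresponds to $1<Y<Y_*$. On it $\omega^+$ is real, and $(x+\eps)\omega^+=q$ by Lemma 3.1.

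In the coordinate $e^{-\eps t}=x/(x+\eps)$, the function $\omega^+$ is therefore bounded and holomorphic in a small lower half-disc, and real on the negative axis. By symmetry, $S=2i\im\omega^+(2L)$. So $S=0$ exactly when $\omega^+$ is real for all real $t\ge2L$. By Schwarz reflection and Riemann's theorem on removable singularities, this holds exactly when $q$ is analytic at $Y=1$.

\textit{Step 3.} By Step 2 and Lemma 3.2, $S\not\equiv0$. The Blaschke condition in the disc $|\eps-\eps_0/2|<\eps_0/2$ shows that the small positive zeros of $S$ have a finite sum. Since $\kappa\asymp1/\eps$, the lemma follows.
\end{proof}

\begin{lemma}
For some $\lambda\in(2,\lambda_*)$, equation (3.2) has a positive analytic solution on $[0,\infty)$ with $p(0)=2$ and $p=2\lambda+O(Y^{-1/K})$.
\end{lemma}

\begin{proof}
Near $\lambda_*$ we use $\kappa$ as the parameter. The harmonic series diverges, so by Lemma 3.3 there is a large integer $j$ such that $\cZ$ has no point with $j\le\kappa\le j+2$.

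For non-integer $\kappa$, let $p_s$ be the solution that is analytic at the sonic point. Let $\sigma_+$ be the sign of $p_s-q$ just to the right of $Y=1$, and $\sigma_-$ the sign of $p_s-p_c$ just to the left. Each sign is locally constant where it is nonzero. By the choice of $j$, the sign $\sigma_+$ is nonzero and constant on each of $(j,j+1)$ and $(j+1,j+2)$.

Let $n\in\{j,j+1,j+2\}$. In (3.3) we have $c\ne0$ at $\kappa=n$, since otherwise every solution would be analytic. For nearby $\kappa$, the solution $p_s$ corresponds to $V=cx^n/(n-\kappa)$. At a fixed small $x\neq0$ this is unbounded as $\kappa\to n$, while the values corresponding to $q$ and $p_c$ stay bounded. Solutions of (3.3) do not cross for $x\ne0$. Hence, for $\kappa$ near $n$,
\[
\sigma_+=\operatorname{sgn}\frac c{n-\kappa},\qquad \sigma_-=(-1)^n\sigma_+.
\]
In particular, $\sigma_+$ changes at $j+1$, so $\sigma_+=1$ on one of the two intervals. Near the ends of that interval $\sigma_-$ takes opposite values, so it vanishes somewhere inside. For this parameter, $p_s=p_c$ on the left and $p_s>q$ on the right. Lemma 3.1 completes the proof.
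\end{proof}

\begin{proof}[Proof of Theorem 2.1 for $k<5$]
With $p$ from Lemma 3.4, define $Y(r)$ and $G$ by
\[
r^2=Y\exp\int_0^Y\Big(\frac2{p(s)}-1\Big)\frac{ds}s,\qquad G=\Big(\frac Y{\beta^2r^2}\Big)^{1/K}.
\]
Then $G$ is a smooth positive function of $r^2\in[0,\infty)$ and solves (3.1). Since $rG_r/G=(p-2)/K$ tends to $\alpha$ at a power rate, $G\asymp\jy^\alpha$. By (3.2), all $(r\partial_r)^jp$ are bounded. This gives (2.5) for $G$.

Let $\bar U$ be the smooth radial field that solves the first equation of (2.4). By (3.1), the left side of the second equation is a smooth radial field with zero divergence, so it vanishes. Its radial component gives $\beta(r^b\bar U)_r=r^{b-1}G^{-K}G_r=O(r^{-2})$. Thus $\bar U=O(r^{-b})$, and differentiation gives the rest of (2.5).
\end{proof}

\section{Viscous profiles}

Now let $k>5$ and $\beta=1/2$, so that $a=1/K<1/6$. With $\bar U=-\nabla\Psi$, the system (2.4) follows from
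\begin{equation}
D:=\Delta\Psi=aG-\tfrac r2G_r=F-P_0(G),\qquad F=\tfrac r2\Psi_r-a\Psi. \tag{4.1}
\end{equation}
We prescribe $G(0)=G_0>0$ and $\Psi(0)=-G_0-P_0(G_0)/a$. For the unknowns $(G,\Psi,\Psi_r/r)$, as functions of $r^2$, the exponents at the origin are $a-G_0^{-K}$, $0$ and $-3/2$. So Lemma A.1 gives a smooth radial solution, depending analytically on $G_0$.

By the \textit{orbit} of $G_0$ we mean this solution on the maximal interval $[0,r_D)$ where $D>0$. Put $\xi=\log r$, ${}'=d/d\xi$, $\eps=2/r^2$ and
\[
\gamma=r^{2a}G,\quad m=\gamma+2r^{2a-1}\Psi_r,\quad \theta=m-4ar^{2a-2}\Psi,\quad f(\gamma)=\gamma+4P_0(\gamma).
\]
Then (4.1) takes the form
\begin{equation}
\begin{aligned}
m'&=(3+2a)\gamma-(3-2a)m,\\
\theta'&=(3+4a)\gamma-(1+2a)m-(2-2a)\theta,\\
\eps(\gamma'-4a\gamma)&=f(\gamma)-\theta.
\end{aligned} \tag{4.2}
\end{equation}
Since $D>0$, every orbit satisfies
\begin{equation}
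\gamma'<4a\gamma,\qquad \theta>f(\gamma),\qquad m>\gamma. \tag{4.3}
\end{equation}
These bounds show that an orbit can end only at a zero of $D$. By (4.1),
\[
D_r=\Big(\frac r2-\frac2rG^{-K}\Big)D+\frac{2a}rG^{-k}-\Big(a+\frac12\Big)\Psi_r.
\]
If $D=D_r=0$, this gives $D_{rr}=2a(2a-1)r^{-2}G^{-k}<0$, which is impossible at a first zero. Hence the set $\mathcal I=\{G_0:r_D<\infty\}$ is open, and $r_D$ is continuous on it.

We also use the variables $X=4\gamma^{-K}$, $z=D/G-a$ and $w=(a+\frac12)(m/\gamma-1)-a$. They satisfy
\begin{equation}
\begin{aligned}
X'&=2KX(z-a),\\
w'&=(2z-3)w+(1+4a)z-2a(1-a),\\
\eps z'&=\big(1-X+2\eps(z+a)\big)z-w.
\end{aligned} \tag{4.4}
\end{equation}
Setting $z=-a$ in the last equation, we see that
\begin{equation}
\text{an orbit cannot end at a point where } w<a(X-1). \tag{4.5}
\end{equation}

The function $f$ is convex and $f'=1-X$. Denote its minimum point by $\gamma_s$. The \textit{reduced system} is (4.2) with $\eps=0$. It has one equilibrium $(\gamma_e,m_e,\theta_e)$, at which $X=X_e=(4-8a)/(3-2a)$. Since $k>5$, we have $X_e>1$, that is, $\gamma_e<\gamma_s$. We fix $\gamma_1>\gamma_s$ so close to $\gamma_s$ that $f(\gamma_1)<\theta_e$ and Lemma 4.2 below applies.

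\begin{lemma}
There are an open neighbourhood $\mathcal O$ of the equilibrium and a number $\xi_0$ such that every orbit lying in $\mathcal O$ at some $\xi>\xi_0$ has $r_D=\infty$. We call such orbits captured. If $r_D=\infty$ and $\gamma\le\gamma_1$ for all large $\xi$, then the orbit is captured.
\end{lemma}

\begin{proof}
Denote deviations from the equilibrium by tildes. Put $\varrho=(3+2a)/(3+4a)$ and $\zeta=\tilde m-\varrho\tilde\theta$. Then
\[
\zeta'=-c_1\zeta+c_2\tilde\theta,\qquad \tilde\theta'=(3+4a)\tilde\gamma-(1+2a)\zeta-c_3\tilde\theta,
\]
where $c_1=3-2a-\varrho(1+2a)$, $c_2=\varrho^2(1+2a)-\varrho$ and $c_3=2-2a+\varrho(1+2a)$ are positive. Let
\[
V=\tilde\theta^2+(1+2a)c_2^{-1}\zeta^2+(3+4a)\eps\tilde\gamma^2.
\]
The mixed terms cancel in $V'$, and $\tilde\gamma(f(\gamma)-\theta_e)\le0$ for $\gamma\le\gamma_1$. Hence
\begin{equation}
V'\le-cV+C\eps\quad\text{while }\gamma\le\gamma_1. \tag{4.6}
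\end{equation}
Choose $\sigma$ small, then $\sigma'$ small, then $\xi_0$ large. By (4.6) and $f'(\gamma_e)<0$, the set $\{|\tilde\gamma|<\sigma,\ V<\sigma'\}$ is invariant for $\xi>\xi_0$. In it $w<a(X-1)$, so (4.5) gives the first assertion.

In the second case, (4.6) gives $(m,\theta)\to(m_e,\theta_e)$. The last equation of (4.2) then gives $\gamma\to\gamma_e$.
\end{proof}

Call a point with $\theta=f(\gamma)$ and $X>1$ \textit{safe} if its reduced trajectory stays in $\{X>1,\ w<a(X-1)\}$ and tends to the equilibrium. By Lemma A.3 and (4.5), if the values of a sequence of orbits at times $\xi_j\to\infty$ converge to a safe point, then these orbits are captured for large $j$.

\begin{lemma}
(i) Exactly one reduced trajectory $\Gamma$ in $X<1$ issues from $(X,w)=(1,0)$. Along it, $\gamma'>0$, $\gamma\to\infty$, $m/\gamma\to1$ and $\theta/\gamma\to1$.

(ii) Points with $\theta=f(\gamma)$, $X>1$ and $w\le0$ are safe.

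(iii) Let $Q$ be the point of $\Gamma$ where $\gamma=\gamma_1$. Let $Q'$ be the point with $\theta=f(\gamma)$ and $X>1$ that has the same $(m,\theta)$. If $\gamma_1$ is close to $\gamma_s$, then $Q'$ is safe.
\end{lemma}

\begin{proof}
For the reduced system, $w=(1-X)z$. So (4.4) gives
\[
(X-1)z'=R(X,z):=2(z+a)(1-a-z)-Xz(2kz+1).
\]
We have $R(X,-a)<0<R(X,0)$ and $R(X,a)=a(3-2a)(X_e-X)$. Hence the roots of $R(1,\cdot)$ satisfy
\[
-a<z_-<0<a<z_+,\qquad 2(z_-+z_+)=a-4a^2.
\]

(i) Multiply the reduced field in the $(X,w)$ plane by $1-X$. The point $(1,0)$ becomes a saddle, with eigendirections $w=z_\pm(1-X)$ and eigenvalues $2K(a-z_\pm)$. Its unstable branch in $X<1$ is $\Gamma$. On it $-a<z<0$, by the signs of $R$. Therefore $X'\le-2X$ and $z\to-a$, which gives the limits.

(ii) Here $z\ge0$. This persists, and $z$ stays bounded, since $R<0$ for $z\ge1$. The variable $X$ decreases only when $z<a$. In that case, for $X$ near $1$, we have $R\ge c>0$. So $z$ increases, and
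\begin{equation}
\frac{d\log(X-1)}{dz}=\frac{2KX(z-a)}{R} \tag{4.7}
\end{equation}
is bounded. Once $z\ge a$, this inequality persists while $X<X_e$. Thus $X$ stays away from $1$. Convergence follows from (4.6) with $\eps=0$.

(iii) Let $X=1-\eta$ at $Q$, so that $w=z_-\eta+O(\eta^2)$ there. At $Q'$ we have $X=1+\eta+O(\eta^2)$. Since $m$ is unchanged, $w=(z_-+a+4a^2)\eta+O(\eta^2)$ at $Q'$. Therefore
\[
z(Q')=z_-+2(z_+-a)+O(\eta),
\]
which exceeds $z_-$ by a fixed amount. If $z(Q')<0$, then (4.7) shows, for small $\eta$, that $z$ increases to $0$ while $X-1\asymp\eta$. Along the way $z>-a$, that is, $w<a(X-1)$. Now (ii) applies.
\end{proof}

\begin{lemma}
The set $\mathcal I$ contains all large $G_0$ and no small $G_0$.
\end{lemma}

\begin{proof}
Let $G_0\le1$. At the origin $w=-2a(1-a)/3$, and (4.4) gives $z=z_2r^2+O(r^4)$ with $z_2>0$. The inequalities $0<z<a/2$ and $w<0$ persist while $X\ge5$. Indeed, $z'>0$ at $z=0$, and $w'<0$ at $w=0$. Also $z'<0$ at $z=a/2$, because $w>-a$ and $\eps=XG^K/2\le X/2$.

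So $X$ decreases to $5$, at a radius with $r^2\ge\frac45G_0^{-K}$. As $G_0\to0$, every limit of the corresponding points is safe, by Lemma 4.2(ii). Thus the orbits of small $G_0$ are captured.

Now suppose that $r_D=\infty$ for a sequence $G_0\to\infty$. Dividing $(G,\Psi)$ by $G_0$, we obtain (4.1) with $G_0^{-K}P_0$ in place of $P_0$. In the limit, $\Psi=-G$ and
\[
\Delta G-\tfrac r2G_r+aG=0,\qquad G(0)=1.
\]
This function has a first zero $r_0$, since $r^2e^{-r^2/4}G_r$ is negative and decreasing while $G>0$. The normalized solutions converge to it on $[0,r_0)$.

Since $D=-\frac12r^{1+2a}(r^{-2a}G)_r>0$ and $G>0$, the integral of $D$ over $[r_0-\sigma,r]$ is at most $C(r)G(r_0-\sigma)$. Hence, for $r\ge r_0$, the normalized $\Psi$ converges locally in $C^1$ to the harmonic function $A(1-r_0/r)$, where $A=-r_0G_r(r_0)>0$. For this function $F<0$ at large $r$. This contradicts $F>D>0$.
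\end{proof}

Let $(G_*,\infty)$ be the unbounded component of $\mathcal I$. Then $G_*>0$, and its orbit has $r_D=\infty$. This orbit is not captured, because capture is an open condition.

\begin{lemma}
On the orbit of $G_*$, we have $\liminf_{\xi\to\infty}\gamma>\gamma_s$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We begin with a compactness remark. Consider pieces of orbits with $\gamma\ge\gamma_s$, starting at times that tend to infinity, with bounded initial values. By (4.3) and Helly's theorem, a subsequence of their translates converges, locally uniformly for $(m,\theta)$ and pointwise for $\gamma$. The positive quantity $\theta-f(\gamma)$ has integral $O(\eps)$ on bounded intervals. So the limit solves the reduced system. In the interior of its interval, $\gamma$ is the larger root of $f(\gamma)=\theta$. In particular, $\gamma$ is continuous there, and $e^{-4a\xi}\gamma$ is nonincreasing.

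\textit{Step 2.} Assume that the lemma is false. We claim that orbits with $G_0>G_*$ close to $G_*$ have no point with
\begin{equation}
\gamma=\gamma_1,\qquad\gamma'=0 \tag{4.8}
\end{equation}
beyond some fixed time $\bar\xi$. Otherwise there are $G_j\downarrow G_*$ and such points $\xi_j\to\infty$.

By our assumption and continuous dependence, these orbits have $\gamma\le\gamma_s+o(1)$ at earlier times that also tend to infinity. Taking last crossing times, we find $\tau_j\to\infty$, $\tau_j<\xi_j$, with
\[
\gamma(\tau_j)\to\gamma_s,\qquad\gamma'(\tau_j)\ge0,\qquad\gamma\ge\gamma_s\ \text{ on }[\tau_j,\xi_j].
\]
By (4.2)--(4.3), $\theta(\tau_j)\to f(\gamma_s)$ and $\xi_j-\tau_j\ge c>0$. Also $m(\tau_j)$ is bounded, since otherwise $\theta$ would become negative before $\xi_j$. So Step 1 applies.

The limit cannot have $\gamma=\gamma_s$ on an interval, since it would then be an equilibrium. Where it leaves $\gamma_s$, the growth of $\gamma$ is at most linear. So $\theta'=0$ there, which means $w=0$. By Lemma 4.2(i), the limit is $\Gamma$.

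\textit{Step 3.} We show that $\xi_j-\tau_j$ is bounded. Otherwise, for any fixed small $\sigma$ and large $L$, some of these orbits with $j$ arbitrarily large enter, before $\xi_j$, the set
\[
\theta>L,\qquad|m-\theta|<\sigma\theta,\qquad\theta-\gamma<\sigma\theta.
\]
In this set, $\theta'\ge(4a-C\sigma)\theta>0$ and $(m-\theta)'=2a(\theta-\gamma)-(2-4a)(m-\theta)$. So an orbit can leave only through $\theta-\gamma=\sigma\theta$, at some value $\theta_0\ge L$.

For a subsequent time depending only on $\sigma$, we have $|\theta-\theta_0|\le\sigma\theta_0/4$ and $\gamma\le(1-3\sigma/4)\theta_0$. If $L$ is large, it follows that $f(\gamma)-\theta\le-\sigma\theta_0/4$ while $\gamma\ge\gamma_s$. Hence $\gamma\ge\gamma_s$ can hold only for a further time $O(\eps)$. Whether or not the orbit leaves the set, we get $\theta(\xi_j)\ge L/2$. But (4.8) gives $\theta(\xi_j)\to f(\gamma_1)$, a contradiction.

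\textit{Step 4.} It follows that the points (4.8) converge to $Q$. The function $B=-\eps\gamma'$ satisfies
\[
B'=\theta'+8a\eps\gamma+(f'(\gamma)+4a\eps)B/\eps,\qquad B(\xi_j)=0.
\]
Near $Q$ we have $\theta'\ge c>0$ and $f'>0$. Therefore $B\ge c(\xi-\xi_j)$, and $\gamma$ drops by a fixed small amount in time $O(\sqrt\eps)$. By (4.2), it keeps decreasing and reaches any prescribed neighbourhood of $\gamma(Q')$ in a further time $O(\eps)$. During this passage $D>0$, and $(m,\theta)$ changes by $o(1)$. Since $Q'$ is safe, the orbits are captured. This contradicts $G_j\in\mathcal I$ and proves the claim of Step 2.

\textit{Step 5.} The orbit of $G_*$ is not captured, so by Lemma 4.1 it exceeds $\gamma_1$ at arbitrarily late times. By our assumption, it therefore crosses $\gamma_1$ downwards infinitely often. Increase $\bar\xi$ so that $\gamma(\bar\xi)\ne\gamma_1$ on this orbit.

For $G_0>G_*$ close to $G_*$, count the points of $(\bar\xi,\log r_D)$ where $\gamma=\gamma_1$ and $\gamma'<0$. There are no tangencies (4.8), and $\gamma'=4a\gamma>0$ at $r_D$. So this number is finite and locally constant in $G_0$, hence constant. By continuous dependence, it tends to infinity as $G_0\downarrow G_*$. This contradiction proves the lemma.
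\end{proof}

\begin{proof}[Proof of Theorem 2.1 for $k>5$]
Take the orbit of $G_*$. By Lemma 4.4, $P_0(G)=O(r^{2-2a})$. By (4.2)--(4.3), $\gamma$, $m$ and $\theta$ are $O(r^{4a})$. So $\Psi_r=O(r^{1+2a})$, and $F$ grows at most polynomially. Integrating $F_r=\frac r2(F-P_0(G))-(a+\frac12)\Psi_r$, we obtain
\begin{equation}
F(r)=\int_0^\infty e^{-\tau/4}\Big(\frac{P_0(G)}4+\frac{2a+1}4\,\frac{\Psi_r}r\Big)\big(\sqrt{r^2+\tau}\,\big)\,d\tau. \tag{4.9}
\end{equation}
Thus $F=O(r^{2-2a})$. The identities
\begin{equation}
(r^{-2a}\Psi)_r=2r^{-1-2a}F,\qquad r\Psi_r=2(F+a\Psi) \tag{4.10}
\end{equation}
give $\Psi_r=O(r^{1-2a})$, that is, $m-\gamma$ is bounded. Since $m'=4am-(3+2a)(m-\gamma)$, we get $m=m_\infty r^{4a}+O(1)$.

If $m_\infty=0$, Step 1 above would give a reduced trajectory confined to a compact subset of the strip $0<X<1$. This strip contains no equilibrium, so the Poincar\'e--Bendixson theorem excludes such a trajectory. Hence $m_\infty>0$ and $G\asymp\jy^{2a}$.

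Now (4.9) and (4.10) give, in turn, $F=O(r^{-2a})$, $\Psi_r=O(r^{2a-1})$ and $F=O(r^{2a-2})$. Since $b=1-2a$, this proves (2.5) for $j=0$. If (2.5) holds up to order $j$, then (4.9) gives $\partial_r^iF=O(r^{2a-2-i})$ for $i\le j$. Then (4.1) gives (2.5) for order $j+1$.
\end{proof}

\section{Formation of congestion}

Let $T=e^{-s_0}$ with $s_0$ large, and introduce
\[
s=-\log(T-t),\quad y=e^{\beta s}x,\quad g=\frac1\rho-1=e^{\eta-as},\quad u=e^{\beta bs}U.
\]
For radial solutions, (1.1) becomes
\begin{equation}
\cD\eta=a+\cA\dv U,\qquad \cD U+\beta bU=\cB\nabla\eta+e^{-(1-2\beta)s}(1+g)\Delta U, \tag{5.1}
\end{equation}
where
\[
\cD=\partial_s+v\cdot\nabla,\quad v=\beta y+e^{-as}U,\quad\cA=(1+g)e^{-\eta},\quad\cB=\varpi(g)e^{-k\eta}.
\]
Here $\varpi(g)=(1+g)^kh(1/(1+g))$ is smooth and positive on $[0,\infty)$, and $\varpi(0)=1$. We put $J=\cA/\cB$, $\cC=\sqrt{\cA\cB}$, $\bar\eta=\log G$ and $c=G^{-K/2}$. The pair $(\bar\eta,\bar U)$ is a stationary solution of the formal limit of (5.1) as $s\to\infty$.

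We need a radial weight $\phi\asymp\jy^{7/8}$ with $|\nabla\log\phi|\le C/\jy$ and
\begin{equation}
\Theta:=\beta(1-y\cdot\nabla\log\phi)\ge\delta_0+(1-\iota)\,c\,|\nabla\log(c/\phi)|,\qquad\delta_0>0. \tag{5.2}
\end{equation}
For $k>5$, take $\phi=\jy^{7/8}$. For $k<5$, take $\phi=c\,(1+r^2/L^2)^{(1/\beta-1/8)/2}$. By Theorem 2.1, for all large $L$,
\[
\frac\Theta\beta=\frac p2-\Big(\frac1\beta-\frac18\Big)\frac{r^2}{L^2+r^2}\ge\min\Big\{\frac{\inf p}4,\frac1{16}\Big\}.
\]
The last term of (5.2) is $O(1/L)$, so (5.2) holds for large $L$.

Our energy estimates rest on the following computation. Suppose that
\begin{equation}
\begin{aligned}
\cD\zeta+j\beta\zeta&=\cA\dv V+j\nabla\cA\cdot V+h_1,\\
\cD V+j\beta V&=\cB\nabla\zeta+j\zeta\nabla\cB+h_2.
\end{aligned} \tag{5.3}
\end{equation}
Put $W=\phi^{2j-3}$ and $\mathsf e=W(\zeta^2+J|V|^2)$. Multiplying by $2W\zeta$ and $2WJV$, we find
\begin{multline}
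\partial_s\mathsf e+\dv(v\mathsf e-2W\cA\zeta V)\\
\le(\Xi-2j\Theta)\mathsf e+4j\Lambda W\sqrt J\,|\zeta||V|+2W(\zeta h_1+JV\cdot h_2), \tag{5.4}
\end{multline}
where $\Lambda=\cC|\nabla\log(\cC/\phi)|$ and
\[
\Xi=|\phi^3\dv(\phi^{-3}v)|+2j|(v-\beta y)\cdot\nabla\log\phi|+|\cD\log J|+\cC|\nabla\log(\cA\phi^{-3})|.
\]

For even $N$, write $\eta_N=\Delta^{N/2}\eta$ and $U_N=\Delta^{N/2}U$. With $\ell=\min\{\jy,e^{\beta s}\}$, define
\[
A(s)=\sup_y\big(|\eta-\alpha\log\ell|+\ell^b|U|\big),\qquad E(s)=\int\phi^{2N-3}(\eta_N^2+J|U_N|^2)\,dy.
\]
Let $\chi$ be a smooth radial cutoff, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. The \textit{truncated profile} at $s=s_0$ is
\[
\eta=\chi\bar\eta+(1-\chi)\big(as_0+\log(1/\rho_\infty-1)\big),\qquad U=\chi\bar U.
\]
By (2.5), it satisfies $A\le A_0-1$ and $E\le E_0-1$, where $A_0$ and $E_0=E_0(N)$ do not depend on $s_0$. We first show that closeness to the profile on one ball $B_R$ controls the solution everywhere.

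\begin{lemma}
For every sufficiently large even $N$, there are $M$, an arbitrarily large $R$, and $\sigma>0$ such that the following holds for large $s_0$. If $A(s_0)\le A_0$, $E(s_0)\le E_0$ and
\begin{equation}
\|(\eta-\bar\eta,U-\bar U)\|_{C^2(B_R)}\le\sigma\quad\text{on }[s_0,s_1], \tag{5.5}
\end{equation}
then, on the same interval, $A\le2A_0+4$, $E\le M$ and
\begin{equation}
\phi^i\big(|\nabla^i\eta|+\ell^b|\nabla^iU|\big)\le C_M,\qquad i=1,2. \tag{5.6}
\end{equation}
\end{lemma}

\begin{proof}
We assume the bounds on $A$ and $E$ and improve them. Constants $C$ may depend on $A_0$, constants $C_N$ also on $N$, and constants $C_M$ also on $M$. None of them depends on $R$. The parameters are chosen in the order $N,M,R,\sigma,s_0$.

\textit{Step 1.} The bound on $A$ gives $g\le C$, $\cA\asymp\ell^{-\alpha}$, $\cB\asymp\ell^{-k\alpha}$, $J\asymp\ell^{2b}$ and $\cC\le C$.

Cover $\mathbb R^3$ by balls with centres $y_i$ and radii a small fixed multiple of $\phi_i=\phi(y_i)$, whose doubles have bounded overlap. Then
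\begin{equation}
\sum_i\phi_i^{-1}\le C\int\phi^{-4}dy<\infty. \tag{5.7}
\end{equation}
Rescale the $i$th ball to $B_1$. Let $\tilde w=(\tilde\eta,\tilde U)$ be the rescaled pair $(\eta-\alpha\log\ell(y_i),\ell(y_i)^bU)$, and let $e_i^2$ be the part of $E$ on the double ball. By interior elliptic regularity,
\[
\|\tilde w\|_{L^\infty(B_2)}\le C,\qquad\|\tilde w\|_{H^N(B_1)}\le C_N(1+e_i).
\]
This gives (5.6). Call a ball inner if $|y_i|\le R/2$, and outer otherwise. On inner balls, (2.5) and (5.5) give the better bound $\|\tilde w\|_{C^2}\le C$.

\textit{Step 2.} Apply $\Delta^{N/2}$ to (5.1). We use $\nabla\dv U=\Delta U$ and, for radial $f$,
\[
(\nabla\cB\cdot\nabla)\nabla f=\nabla\cB\,\Delta f-\frac{2\cB_r}r\nabla f,\qquad\Big|\frac{\cB_r}r\Big|\le|\nabla^2\cB|.
\]
We find that $(\eta_N,U_N)$ solves (5.3) with $j=N$. Apart from the viscous term, $(h_1,h_2)$ consists of three groups of terms.

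(a) The terms $(\partial_\eta\cA)(\dv U)\eta_N$ and $\eta_N\nabla\cB-\beta bU_N$. Together with $\Xi\mathsf e$, they contribute to (5.4) at most $C\mathsf e$ in $B_R$, and at most $(C+C_M/\phi)\mathsf e$ outside.

(b) The commutators with $e^{-as}U\cdot\nabla$. By Step 1 and (5.7), their contribution to $E'$ is at most $C_Me^{-as}$.

(c) The remaining terms of the Leibniz formula. After rescaling, they are bounded by $C_N\phi_i^{-1}$ times products of derivatives of $\tilde w$. Each factor has order between $1$ and $N-1$, and the total order is $N+1$. By the Gagliardo--Nirenberg inequalities, such a product has $L^2$ norm at most $C_N(\|\tilde w\|_{C^2})(1+\|\tilde w\|_{H^{N-1}})$. After interpolation, the inner balls contribute at most
\[
C_N\sum_i\phi_i^{-1}(1+e_i)^{2-1/N}\le C_N(1+E)^{1-1/(2N)}.
\]
An outer ball contributes at most $C_M\phi_i^{-1}$. By (5.7), the sum of these is at most $1$ for large $R$.

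For the viscous term, integration by parts and Young's inequality give
\[
2\int WJU_N\cdot\Delta^{N/2}\big((1+g)\Delta U\big)\le-\int WJ|\nabla U_N|^2+\sum_i\mathcal V_i,\qquad 0\le\mathcal V_i\le C_M\phi_i^{-2}.
\]
On inner balls, the terms with derivatives of $g$ tend to zero as $s_0\to\infty$. Hence $\mathcal V_i\le C_N\phi_i^{-2}\|\tilde U_N\|_{L^2(B_1)}^2+o(1)$ there.

\textit{Step 3.} Let $k<5$. The viscous errors carry the factor $e^{-(1-2\beta)s}$, which tends to zero. The term with $\Lambda$ in (5.4) is at most $2N\Lambda\mathsf e$. Moreover, $\Theta-\Lambda\ge\delta_0/2$. This follows from (5.2) and (5.5) in $B_R$, and from $\Lambda\le C_M/\phi$ outside.

Let $k>5$. The outer contributions of $\Lambda$ and $\mathcal V_i$ are small for large $R$. On inner balls $\Lambda\le C/\phi$, so
\[
4N\Lambda\sqrt J\,|\eta_N||U_N|\le\eta_N^2+C_N\phi^{-2}J|U_N|^2.
\]
Since $\tilde U$ is bounded, Ehrling's lemma gives $\|\tilde U_N\|_{L^2}^2\le\tau\|\nabla\tilde U_N\|_{L^2}^2+C_N(\tau)$ on $B_1$, for every $\tau>0$. So the last term above and the inner $\mathcal V_i$ are absorbed by the dissipation, up to a constant $C_N$.

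In both cases, integration of (5.4) gives, for large $N$,
\[
E'\le-2E+C_N(1+E)^{1-1/(2N)}\le-E+C_N'.
\]
We choose $M>\max\{E_0,C_N'\}$. Then $E<M$.

\textit{Step 4.} In $B_R$, the expression defining $A$ is at most $A_0$, by (5.5). For $|y|>R$, keep $x$ fixed and go back in time until $|y|=R$ or $s=s_0$. Along this line, (5.1) and (5.6) give
\[
\Big|\frac d{ds}(\eta-as)\Big|+(e^{-\beta s}\ell)^b\Big|\frac d{ds}(e^{\beta bs}U)\Big|\le\frac{C_M}\phi.
\]
The integral of the right side is at most $C_MR^{-7/8}$, and $e^{-\beta s}\ell$ changes by a factor $1+O(R^{-2})$. Hence $A\le2A_0+2$ for large $R$.
\end{proof}

We now define a Banach space $\cX$ and a perturbation $w(s)\in\cX$, which solves an equation
\begin{equation}
w_s=\mathcal Lw+f. \tag{5.8}
\end{equation}

For $k<5$, let $\cX$ consist of the radial pairs in $H^n(B_R)$, with $n\ge4$ even. Put $w=(\eta-\bar\eta,U-\bar U)$ and
\[
\mathcal L(\zeta,V)=\big(-\beta y\cdot\nabla\zeta+G^{-1}(\dv V-\zeta\dv\bar U),\ -\beta y\cdot\nabla V-\beta bV+\nabla(G^{-k}\zeta)\big).
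\]

For $k>5$, let $\bar\Psi$ be the potential found in Section 4. Define $\Psi$ by $\nabla\Psi=-U$ and by the equation $\Psi_s-a\Psi-\Delta\Psi=P_0(e^\eta)$ at $y=0$. Its value at $(0,s_0)$ is free. With $Z=e^\eta+\Psi$, the system (5.1) splits into
\begin{equation}
\begin{aligned}
Z_s+\tfrac12y\cdot\nabla Z-aZ&=P_0(Z-\Psi)+f_0+f_1,\\
\Psi_s+\tfrac12y\cdot\nabla\Psi-a\Psi-\Delta\Psi&=P_0(Z-\Psi)+f_1.
\end{aligned} \tag{5.9}
\end{equation}
Here $f_0=g(\dv U-U\cdot\nabla\eta)$, $f_1(0,s)=0$ and
\[
\nabla f_1=e^{-as}U\cdot\nabla U-(\varpi(g)-1)e^{-k\eta}\nabla\eta-g\Delta U.
\]
Put $w=(Z-G-\bar\Psi,\Psi-\bar\Psi)$ and
\[
\mathcal Lw=(a-\tfrac12y\cdot\nabla)w+(0,\Delta w_2)-c^2(w_1-w_2)(1,1).
\]
In this case $\cX$ is the completion of the radial $C_c^\infty$ pairs in the norm
\[
|w(0)|+[w],\qquad [w]=\sup_{y\ne0}|y|^{-1/2}|w(y)-w(0)|.
\]

\begin{lemma}
The operator $\mathcal L$ defines a strongly continuous semigroup on $\cX$ whose essential spectral radius is less than $1$ for $s>0$. For $k<5$, this holds for some $n$ depending only on the profile, and for all large $R$.
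\end{lemma}

\begin{proof}
Let $k<5$ and $\beta R\ge c(R)$. We use (5.4) with $v=\beta y$, $\cA=G^{-1}$ and $\cB=G^{-k}$. The flux through $\partial B_R$ is nonnegative. So the case $j=0$ gives uniqueness in $B_R$ without boundary conditions. To obtain existence, extend the data, cut off the operator outside $B_{2R}$, and solve the resulting symmetrizable hyperbolic system. This gives a semigroup on the radial pairs in each $H^j(B_R)$.

As in Lemma 5.1, $\Delta^{n/2}w$ solves (5.3) with $j=n$. The coefficients of the terms of order $n$ in $(h_1,\sqrt Jh_2)$, measured against $(\zeta,\sqrt JV)$, are bounded independently of $n$ and $R$, and so is $\Xi$. By (5.2), for large $n$,
\[
\frac d{ds}\int_{B_R}\mathsf e\le-2\int_{B_R}\mathsf e+C\|w\|_{H^{n-1}}^2.
\]
For radial pairs, $\|\Delta^{n/2}w\|_{L^2}+\|w\|_{H^{n-1}}$ is equivalent to the norm of $H^n(B_R)$. Therefore
\[
\|e^{s\mathcal L}w\|_{H^n}\le Ce^{-s}\|w\|_{H^n}+C(s)\|w\|_{H^{n-1}}.
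\]
The embedding $H^n\subset H^{n-1}$ is compact. By Nussbaum's formula \cite{Nu}, the essential spectral radius is at most $e^{-s}$.

Let $k>5$. Consider the scalar semigroups
\begin{align*}
T_1(s)\varphi(y)&=\exp\Big(as-\int_0^sc^2(e^{-\tau/2}y)\,d\tau\Big)\varphi(e^{-s/2}y),\\
T_2(s)\varphi(y)&=e^{as}\big(e^{(1-e^{-s})\Delta}\varphi\big)(e^{-s/2}y).
\end{align*}
By scaling, $[e^{t\Delta}\varphi]\le C[\varphi]$ uniformly in $t$. So each $T_i(s)$ is the sum of an operator of rank one and an operator of norm at most $Ce^{(a-1/4)s}$. Both semigroups are strongly continuous, and $\mathcal L$ is a bounded perturbation of the generator of $(T_1,T_2)$. Thus
\begin{align*}
w_1(s)&=T_1(s)w_1(0)+\int_0^sT_1(s-\tau)c^2w_2(\tau)\,d\tau,\\
w_2(s)&=T_2(s)w_2(0)+\int_0^sT_2(s-\tau)c^2(w_2-w_1)(\tau)\,d\tau.
\end{align*}
Since $c^2=O(\jy^{-2})$, the operators $c^2T_2(\tau)$ and $T_2(\tau)c^2$ are compact for $\tau>0$, by the Arzel\`a--Ascoli theorem. Strong integrals of compact operators are compact \cite[Theorem C.7]{EN}. So the second integral, and then the first, depends compactly on the data. Since $a<1/4$, the lemma follows.
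\end{proof}

Fix $n$ as in Lemma 5.2, and then $N,M,R,\sigma$ as in Lemma 5.1, with $N\ge n+4$ if $k<5$. From now on, constants may depend on these numbers. Put $\delta_1=\min\{a,1-2\beta\}$ if $k<5$, and $\delta_1=\min\{a,1/4-a\}$ if $k>5$.

\begin{lemma}
Under the hypotheses of Lemma 5.1,
\begin{equation}
\|f\|_\cX\le C\big(\|w\|_\cX^{3/2}+e^{-\delta_1s}\big)\quad\text{whenever }\|w\|_\cX\le1. \tag{5.10}
\end{equation}
Moreover, the left side of (5.5) is bounded by a constant times a positive power of $\|w\|_\cX$.
\end{lemma}

\begin{proof}
The pair $(\eta,U)$ is bounded in $H^N(B_R)$, so the last assertion follows by interpolation.

Let $k<5$. The function $f$ consists of terms quadratic in $(w,\nabla w)$, and of terms of order at most two that carry a factor $e^{-as}$ or $e^{-(1-2\beta)s}$. Since $\|w\|_{H^{n+1}}\le C\|w\|_{H^n}^{3/4}$, we get (5.10).

Let $k>5$. Since $b>\alpha$, (5.6) gives $|f_0|+|\nabla f_0|+\phi|\nabla f_1|\le Ce^{-as}$. So $f_0$ and $f_1$ have norm $O(e^{-as})$. It remains to estimate
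\[
P_0(e^\eta)-P_0(G)-P_0'(G)(e^\eta-G).
\]
For $|y|\le e^{s/2}$ we have $e^\eta\asymp G$, and this expression is at most $C\jy^{-2}|w|^2\le C\|w\|_\cX^2$. Near the origin, it differs from its value at $0$ by at most $C\|w\|_\cX^2|y|^{1/2}$. For $|y|\ge e^{s/2}$, each of its terms is $O(e^{-(1-a)s})$. This proves (5.10).
\end{proof}

\begin{proof}[Proof of Theorem 2.2]
Let $\Pi$ and $\delta_2$ be given by Lemma A.4, and put $\delta=\frac12\min\{\delta_1,\delta_2\}$. Choose a scalar product on $\Pi\cX$ with $\langle\mathcal Lz,z\rangle\ge-\frac\delta2|z|^2$. By density, there is a finite dimensional space $\mathcal E$ of radial $C_c^\infty$ pairs that $\Pi$ maps isomorphically onto $\Pi\cX$.

For the truncated profile, we have $w(s_0)=0$ if $k<5$. If $k>5$, we take $\Psi(0,s_0)=\bar\Psi(0)$, and then $\|w(s_0)\|_\cX\le Ce^{-\delta_1s_0}$. Given $z\in\Pi\cX$ with $|z|\le1$, add to $(\eta,U)$, or to $(Z,\Psi)$ if $k>5$, the element of $\mathcal E$ for which $\Pi w(s_0)=e^{-\delta s_0}z$. For large $s_0$, the resulting data are admissible and satisfy
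\[
A(s_0)\le A_0,\qquad E(s_0)\le E_0,\qquad\|w(s_0)\|_\cX\le Ce^{-\delta s_0}.
\]

Let $s^*(z)$ be the supremum of the times up to which the solution exists and $|\Pi w|\le e^{-\delta s}$. We claim that (5.5) and
\begin{equation}
\|w(s)\|_\cX\le M_1e^{-\delta s} \tag{5.11}
\end{equation}
hold up to $s^*$, for a suitable $M_1$. While they hold, (5.10) gives $\|f\|_\cX\le C(M_1)e^{-3\delta s/2}$. Duhamel's formula for $(I-\Pi)w$ then yields
\[
\|w(s)\|_\cX\le Ce^{-\delta s}+C(M_1)e^{-3\delta s/2}.
\]
Choosing $M_1$ and then $s_0$ large, we improve (5.11). By Lemma 5.3, we also improve (5.5). The claim follows by continuity.

On bounded intervals of $s$, Lemma 5.1 keeps $\rho$ in a compact subset of $(0,1)$. Together with the physical energy identity, it also bounds $(\rho-\rho_\infty,u)$ in $H^N$. So, if $s^*<\infty$, the solution continues past $s^*$ by Lemma A.5, and $|\Pi w(s^*)|=e^{-\delta s^*}$. Whenever this equality is reached, (5.8) gives
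\[
\frac d{ds}\big(e^{2\delta s}|\Pi w|^2\big)\ge\delta-Ce^{-\delta s/2}>0.
\]

Suppose that $s^*(z)<\infty$ for every $z$. By the last inequality, $s^*$ is continuous and equals $s_0$ when $|z|=1$. Then $z\mapsto e^{\delta s^*}\Pi w(s^*)$ retracts the unit ball of $\Pi\cX$ onto its boundary, which is impossible. Hence $s^*(z)=\infty$ for some $z$.

The corresponding solution is smooth on $[0,T)$. Since $e^{-\beta s}\ell\asymp d^{\,\beta}$, the bound on $A$ gives (2.6). The bound on $\nabla u$ in (2.7) follows from (5.6). Finally, $U$ is uniformly close to $\bar U$ on $B_R$, and $\bar U$ does not vanish identically there, because $\dv\bar U(0)=-aG(0)$. This gives the lower bound in (2.7). In particular, $T$ is the life span.
\end{proof}

\appendix
\section{}

We first recall the Briot--Bouquet theorem (see \cite[Chapter 4]{IKSY}).

\begin{lemma}
Let $f(x,v,\lambda)\in\mathbb C^d$ be holomorphic near $(0,0,\lambda_0)$, with $f(0,0,\lambda)=0$. Assume that no eigenvalue (exponent) of $f_v(0,0,\lambda_0)$ is a positive integer. Then $xv'=f$ has exactly one holomorphic solution with $v(0)=0$, and this solution is holomorphic in $(x,\lambda)$.
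\end{lemma}

The next lemma is the Poincar\'e--Dulac normal form with a parameter.

\begin{lemma}
Let $f(x,v,\lambda)$ be scalar and real analytic near $(0,0,\lambda_0)$, with $f(0,0,\lambda)=0$ and $\kappa(\lambda)=f_v(0,0,\lambda)>0$. There is a real analytic $V(x,v,\lambda)$, with $V=0$ and $V_v=1$ at $x=v=0$, which transforms $xv'=f$ into $xV'=\kappa V+c(\lambda)x^n$. Here $c$ is analytic, $n=\kappa(\lambda_0)$ if this number is an integer, and $c\equiv0$ otherwise.
\end{lemma}

\begin{proof}
Let $\mathcal Y=x\partial_x+f\partial_v$, with flow $\varphi_t$. The divisor attached to $x^iv^j$ is $i+(j-1)\kappa$. At $\lambda_0$, it vanishes only for the monomials $v$ and, possibly, $x^n$. Solving degree by degree, we find, for any $d$, a polynomial $V_0$ with coefficients analytic in $\lambda$ such that
\[
\mathcal YV_0=\kappa V_0+cx^n+R,\qquad R=O(|(x,v)|^d).
\]
Take $d\min\{1,\kappa(\lambda_0)\}>\kappa(\lambda_0)$. Then $V_1=\int_0^\infty e^{\kappa t}R\circ\varphi_{-t}\,dt$ converges uniformly in a complex neighbourhood of $(0,0,\lambda_0)$, and $\mathcal YV_1=\kappa V_1+R$. Put $V=V_0-V_1$.
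\end{proof}

We use Tikhonov's theorem \cite{Ti} in the following form.

\begin{lemma}
Consider $u'=f_1(\xi,u,v,\eps)$, $\eps v'=f_2(\xi,u,v,\eps)$, with smooth $f_i$, scalar $v$ and a constant $\eps\ge0$. Let $(u_0,v_0)$ be a continuous solution on $[0,\xi_1]$ for $\eps=0$, along which $\partial_vf_2<0$. If $\eps\downarrow0$ and the initial values tend to $(u_0,v_0)(0)$, then the solutions converge to $(u_0,v_0)$ uniformly on $[0,\xi_1]$.
\end{lemma}

The following decomposition is contained in \cite[Section V.3]{EN}.

\begin{lemma}
Let $e^{s\mathcal L}$ be a strongly continuous semigroup whose essential spectral radius is less than $1$ for $s>0$. There is a projection $\Pi$ of finite rank, commuting with the semigroup, such that the eigenvalues of $\mathcal L$ on its range have nonnegative real parts, and $\|e^{s\mathcal L}(I-\Pi)\|\le Ce^{-\delta_2s}$ for some $\delta_2>0$.
\end{lemma}

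Finally, we state the classical local theory for symmetric hyperbolic--parabolic systems \cite{VH,Ka}, as it applies to (1.1).

\begin{lemma}
Let $N\ge4$, let $(\rho_0-\rho_\infty,u_0)\in H^N(\mathbb R^3)$, and let $\rho_0$ take values in a compact subset of $(0,1)$. Then (1.1), (2.1) has a unique solution with $(\rho-\rho_\infty,u)$ continuous in $H^N$, on a time interval that depends only on this subset and on the norm of the data. Higher regularity is preserved, and the solution depends continuously on the data.
\end{lemma}

Radial symmetry is preserved, by uniqueness. For admissible data, the same energy estimates with the weights $\langle x\rangle^j\langle\tau x\rangle^{-j}$, $\tau\downarrow0$, show that $(\rho-\rho_\infty,u)$ stays in the Schwartz class. This justifies the weighted integrations in Section 5.

\begin{thebibliography}{99}

\bibitem{BPZ} D. Bresch, C. Perrin, E. Zatorska, Singular limit of a Navier--Stokes system leading to a free/congested zones two-phase model, C. R. Math. 352 (2014), 685--690.

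\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, arXiv:2208.09445.

\bibitem{CS} N. F. Carnahan, K. E. Starling, Equation of state for nonattracting rigid spheres, J. Chem. Phys. 51 (1969), 635--636.

\bibitem{Ch} N. Chaudhuri, On weak-strong uniqueness for compressible Navier--Stokes system with general pressure laws, arXiv:1811.08957.

\bibitem{EN} K.-J. Engel, R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Springer, 2000.

\bibitem{FLN} E. Feireisl, Y. Lu, A. Novotn\'y, Weak-strong uniqueness for the compressible Navier--Stokes equations with a hard-sphere pressure law, Sci. China Math. 61 (2018), 2003--2016.

\bibitem{FZ} E. Feireisl, P. Zhang, Quasi-neutral limit for a model of viscous plasma, Arch. Ration. Mech. Anal. 197 (2010), 271--295.

\bibitem{HLX} X. Huang, J. Li, Z. Xin, Blowup criterion for viscous barotropic flows with vacuum states, Comm. Math. Phys. 301 (2011), 23--35.

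\bibitem{IKSY} K. Iwasaki, H. Kimura, S. Shimomura, M. Yoshida, From Gauss to Painlev\'e, Vieweg, 1991.

\bibitem{Ka} S. Kawashima, Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics, Thesis, Kyoto University, 1983.

\bibitem{Kh} A. Khanmamedov, Strongly damped wave equation with exponential nonlinearities, arXiv preprint, 2012.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, Ann. of Math. 196 (2022), 567--778, 779--889.

\bibitem{NNR} \v S. Ne\v casov\'a, A. Novotn\'y, A. Roy, Compressible Navier--Stokes system with the hard sphere pressure law in an exterior domain, arXiv:2202.02663.

\bibitem{Nu} R. D. Nussbaum, The radius of the essential spectrum, Duke Math. J. 37 (1970), 473--478.

\bibitem{Pe} R. L. Pego, Phase transitions in one-dimensional nonlinear viscoelasticity: admissibility and stability, Arch. Ration. Mech. Anal. 97 (1987), 353--394.

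\bibitem{PZ} C. Perrin, E. Zatorska, Free/congested two-phase model from weak solutions to multi-dimensional compressible Navier--Stokes equations, Comm. Partial Differential Equations 40 (2015), 1558--1589.

\bibitem{RT} C. Rousseau, L. Teyssier, Analytical moduli for unfoldings of saddle-node vector fields, Mosc. Math. J. 8 (2008), 547--614.

\bibitem{SWWZ} F. Shao, D. Wei, S. Wang, Z. Zhang, Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases, arXiv:2501.15701.

\bibitem{SWZ} Y. Sun, C. Wang, Z. Zhang, A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations, J. Math. Pures Appl. 95 (2011), 36--47.

\bibitem{Ti} A. N. Tikhonov, Systems of differential equations containing small parameters in the derivatives, Mat. Sb. 31 (1952), 575--586.

\bibitem{VH} A. I. Vol'pert, S. I. Hudjaev, On the Cauchy problem for composite systems of nonlinear differential equations, Math. USSR-Sb. 16 (1972), 517--544.

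\end{thebibliography}
\end{document}
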